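# Lower semicontinuity of plurigenera in Kähler degenerations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a Kähler degeneration the sum of the $m$-th plurigenera of the components of the special fibre is at most the $m$-th plurigenus of the nearby fibres. This is the Kähler case of Nakayama's lower semicontinuity conjecture. It implies that plurigenera are invariant in Kähler families with canonical singularities. The proof runs the multiply twisted extension tower of Chi–Wang–Wang locally, on the singular models of a minimal model program.

## 1. Introduction

For an irreducible compact complex space $W$, let $P_m(W)$ be the $m$-th plurigenus of a resolution. Let $\pi:X\to\Delta$ be a degeneration over a disc, whose central fibre has components $S_i$. Nakayama [Nak] conjectured that
$$\sum_i P_m(S_i)\le P_m(X_t)\qquad(0<|t|\ll1).\tag{1}$$

**Previous results.** Siu [Siu] proved invariance of plurigenera for smooth projective families, and Takayama [Tak] proved (1) for algebraic families. Twisted extension theorems in the projective setting are due to Siu, Păun [Pău], Demailly and Chi–Wang–Wang [CWW].

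Smooth Kähler families were settled in 2026.

- After the nef case [DNWZ, CRW], Li–Păun–Wang–Zhou [LPWZ] proved invariance when the total space is Kähler.
- Liu–Wan [LW] added relative simple normal crossing (snc) boundaries and smooth semipositive twists.
- Hu–Liu [HL] assume only that the fibres are Kähler, and use Kähler abundance.

For Kähler degenerations with reducible fibre, the best result I know is the extension theorem of Chen–Rao–Wang [CRW]. It assumes that the canonical bundle is relatively nef and is big on a component, so that the family is essentially Moishezon.

**New results.** We make no positivity assumption on the canonical bundle.

**Theorem A.** Let $\pi:X\to\Delta$ be a proper surjective morphism from a reduced irreducible complex space, with irreducible general fibre. Suppose $X$ is bimeromorphic over $\Delta$ to a Kähler manifold. Then (1) holds for every $m\ge1$.

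**Corollary B.** Let $\pi:X\to\Delta$ be flat and proper, with $X$ a Kähler space. If $X_0$ is irreducible with canonical singularities, then $P_m(X_t)=P_m(X_0)$ for small $t$.

Both follow from an extension theorem.

**Theorem C.** Let $X$ be a Kähler manifold and $\pi:X\to\Delta$ a proper surjective morphism with connected fibres and reduced central fibre $X_0$. Let $S$ be a component of $X_0$. For $1\le j\le m$, let $L_j$ be a line bundle and $B_j$ a $\mathbb Q$-divisor with coefficients in $[0,1)$, not containing $S$. Assume that:

- $X_0+\sum B_j$ has snc support;
- each $L_j-B_j$ has a smooth metric of semipositive curvature.

Then for every $\sigma\in H^0(S,mK_S+\sum L_j)$ there is a section of $mK_{X/\Delta}+\sum L_j$ near $X_0$ that equals $\sigma$ on $S$ and vanishes on the other components of $X_0$.

This is also new for smooth families. It gives the Kähler version of [CWW, Theorem 1.4] for metrics with divisorial singularities.

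**Corollary D.** Let $\pi:X\to\Delta$ be a proper submersion with connected fibres and $X$ Kähler. Let $B_j$ be arbitrary effective $\mathbb Q$-divisors not containing $X_0$, with $L_j-B_j$ semipositive as above. Then every section of
$$\Big(mK_{X_0}+\sum L_j\Big)\otimes\mathcal J(B_1|_{X_0})\cdots\mathcal J(B_m|_{X_0})$$
extends to a neighbourhood of $X_0$.

**Method.** The key idea of [CWW] is to climb Păun's tower while cycling through the different adjoint bundles $K_X+S+L_j$. This needs an ample bundle, which $X$ may not have. However, a resolution of any bimeromorphic model $X'$ of $X$ has a relatively ample bundle. So the tower extends $\sigma$ locally on every such model, with a vanishing order along the other components that does not depend on the model (§3).

We use this twice. It prevents a minimal model program near the reducible fibre from destroying $S$ (§4). It also gives a uniform lower bound for Kähler–Einstein potentials on $S$ (§5). That bound replaces the uniform estimates on nearby fibres used for smooth families.

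The proof relies on the preprints [HX], [LPWZ] and [LW], through the statements in §2. It does not use abundance. I do not treat arbitrary plurisubharmonic twists, or degenerations in which only the components $S_i$ are assumed to lie in Fujiki's class $\mathcal C$.

## 2. Notation and quoted results

Spaces over $\Delta$ are germs along their central fibre, unless a fixed disc is specified. A *class* is an element of $H^1(\cdot,\mathcal H)$, where $\mathcal H$ is the sheaf of real parts of holomorphic functions.

For a real divisor $E=\sum e_iE_i$ on a manifold, put $\lambda_E=\sum e_i\log|s_{E_i}|^2$, using smooth metrics with $|s_{E_i}|\le1$. Write $dd^c\lambda_E=[E]-\theta_E$. For a prime divisor $P$ on a modification, $\nu_P(\xi)$ denotes Boucksom's minimal multiplicity of a pseudoeffective class $\xi$ along $P$.

We work in the setting of Theorem C, with $\sigma\ne0$, fibre dimension $n\geq 1$, and a Kähler form $\omega$. Identify $K=K_{X/\Delta}$ with $K_X+X_0$. Then $K|_S=K_S+\partial S$, where $\partial S=(X_0-S)|_S$. Put
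$$B=\tfrac1m\sum B_j=B^h+B^v,\qquad M_j=L_j-B_j,\qquad M=\tfrac1m\sum M_j,$$
where $B^v$ is the part of $B$ supported in $X_0$. Put
$$R=X_0-S-B^v,\qquad D=K+B^h+M=K_X+S+\tfrac1m\sum L_j+R .$$
The divisor $R$ has positive coefficient along every component of $X_0$ other than $S$. Shrink $\Delta$ so that, over the punctured disc $\Delta^*$, the map $\pi$ is smooth and $B^h$ is relative snc.

A smooth metric on $K$ defines volume forms $dV_t$ on the smooth loci of the fibres. Set $\mu_t=e^{-\lambda_{B^h}}dV_t$. Let $\theta\in c_1(D)$ be the sum of the curvature of this metric, $\theta_{B^h}$, and the semipositive curvature of $M$.

We use the following results.

**(Q1)** [HX, Theorem 1.4]. Let $E$ be a normal compact Kähler space and $\gamma$ a nef class. Suppose that on a resolution $r:\tilde E\to E$ we have $r^*\gamma=K_{\tilde E}+\Xi+\beta$, where $\beta$ is Kähler and $\Xi$ is an snc real divisor with coefficients $<1$ and $r_*\Xi\ge0$. Then $\gamma$ is the pullback of a Kähler class under a contraction $e:E\to Z_E$.

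**(Q2)** [HX, Theorem 1.5]. Let $W$ be a compact Kähler manifold, $(W,\Xi)$ a klt pair, and $\beta$ a nef and big class. Suppose $\xi=K_W+\Xi+\beta$ is pseudoeffective, and let $\kappa$ be a Kähler class. Then the $\xi$-MMP with scaling of $\kappa$ terminates with a minimal model.

That model is also minimal for $\xi+\tau\kappa$ when $\tau>0$ is small. Hence there is $\tau_0>0$ such that every function $\tau\mapsto\nu_P(\xi+\tau\kappa)$ is affine on $(0,\tau_0)$.

**(Q3)** For $\varepsilon>0$, the volume $v$ of $(D+\varepsilon\omega)|_{X_t}$ is independent of $t\in\Delta^*$. If $D$ is pseudoeffective on these fibres, the solutions with minimal singularities of
$$\langle(\theta+\varepsilon\omega+dd^cu_t)^n\rangle=v\,e^{u_t}\mu_t\tag{2}$$
form a $(\theta+\varepsilon\omega)$-psh function on $\pi^{-1}(\Delta^*)$.

For $B=M=0$, which suffices for Theorem A and Corollary B, this is [LPWZ, Theorem 1.3]. In general it is [LW, Theorem 1.2], together with the verification in [LW] of the hypotheses of their Lemma 2.1. We apply these on discs in $\Delta^*$.

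**(Q4)** [CDM, Theorem 1.1]. If $h$ is a semipositively curved singular metric on a line bundle $\mathcal L$ on $X$, then every section of $(K_X+\mathcal L)\otimes\mathcal I(h)/\mathcal I(h|t|^{-2})$ lifts to a section of $(K_X+\mathcal L)\otimes\mathcal I(h)$.

**(Q5)** [KM92, 11.4.1]. Let $g_0:W_0\to Z_0$ be a morphism of connected compact complex spaces with $g_{0*}\mathcal O=\mathcal O$ and $R^1g_{0*}\mathcal O=0$. Then $g_0$ extends to a morphism from any flat deformation of $W_0$ to a flat deformation of $Z_0$.

For projective morphisms of analytic spaces we also use Kawamata–Viehweg vanishing, the basepoint-free theorem [Nak], and local finite generation of klt canonical rings [DHP, Fuj].

## 3. Models and the tower

A *model* is a normal space $X'$, proper over $\Delta$, with a $\mathbb Q$-line bundle $D'$ and projective modifications $X\xleftarrow{p}Y\xrightarrow{q}X'$ over $\Delta$. We require that $Y$ is smooth and that the following hold.

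- **(M1)** $p^*D=q^*D'+G$, where $G\ge0$ is a $q$-exceptional $\mathbb Q$-divisor.
- **(M2)** Both $p$ and $q$ are open embeddings on $O=Y\setminus\operatorname{Supp}G$.
- **(M3)** $G+p^*X_0+p^*B$ has snc support. There are effective divisors $F_p,F_q$ supported in $G$ such that $-F_p$ is $p$-ample and $-F_q$ is $q$-ample.

We regard $O$ as an open subset of all three spaces. Its complement in $X'$ has codimension at least two. In particular $X'_0$ is reduced.

Define $\Psi_X$ by $K_Y+\Psi_X=p^*(K_X+X_0+B^h)$. Its coefficients are at most $1$. Hence
$$\Psi_X-G=\Lambda+\Psi,\qquad q^*D'=K_Y+\Lambda+\Psi+p^*M,$$
where $\Lambda$ is the strict transform of $X_0'$ and $\Psi$ has coefficients $<1$.

A *stratum* $T$ is an irreducible component of an intersection of components of $\Lambda$. Every stratum meets $O$, by (M3). Put $T'=q(T)$, and let $\Lambda_T$ be the sum of the strata of codimension one in $T$. We also set $\Lambda_Y=\Lambda$.

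Fix $d\geq 1$ with $dB$ and $dD$ integral. For $k\in d\mathbb Z_{\ge0}$ put
$$A_k=kp^*D-\lfloor kG+\Psi\rfloor .$$
The divisor $A_0$ is effective and $q$-exceptional.

**Lemma 1.** Let $T$ be a stratum or $Y$, and let $0\le\Gamma\le\Lambda_T$ be reduced. Then $R^iq_*\mathcal O_T(A_k-\Gamma)=0$ for $i>0$. If $e:T'\to W$ is proper and $-D'$ is $e$-ample, then $R^i(eq)_*\mathcal O_T(A_0-\Gamma)=0$ for $i>0$.

*Proof.* By adjunction, $A_k-\Gamma-K_T$ is the sum of the restrictions to $T$ of
$$(1-\eta')(\Lambda_T-\Gamma)+\{kG+\Psi\}+\eta F_q$$
and
$$p^*M+(k-1)q^*D'-\eta F_q+\eta'(\Lambda_T-\Gamma).$$
For $0<\eta'\ll\eta\ll1$ the first is a klt boundary. The second is relatively ample in both cases. Apply Kawamata–Viehweg vanishing. ∎

**Lemma 2.**

(a) For every stratum $T$, the space $T'$ is normal, and the negative components of $\Psi|_T$ are exceptional over $T'$.

(b) Let $\Gamma$ be a union of components of $\Lambda$, and let $T$ be another component. The ideal of $q(\Gamma)$ in the reduced space $q(\Gamma)\cup T'$ is $q_*\mathcal O_T(A_0-\Gamma)$.

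(c) Let $P\subset T$ be a prime divisor that is not exceptional over $T'$ and not contained in $\Lambda_T$. Put $a=1-\operatorname{ord}_P(\Psi|_T)$. Then $a\in\frac1{dr}\mathbb Z\cap(0,1]$ for some positive integer $r\le1/a$.

*Proof.* Applying Lemma 1 along a chain of strata shows that
$$q_*\mathcal O_Y(A_k)\longrightarrow q_*\mathcal O_T(A_k)\tag{3}$$
is surjective. For $k=0$ the source is $\mathcal O_{X'}$, and the map factors through $\mathcal O_{T'}\subset q_*\mathcal O_T\subset q_*\mathcal O_T(A_0)$. So these inclusions are equalities, which proves (a).

In the same way $\mathcal O_{q(\Gamma)}=q_*\mathcal O_\Gamma(A_0)$, and likewise for $\Gamma+T$. Then (b) follows by pushing forward
$$0\to\mathcal O_T(A_0-\Gamma)\to\mathcal O_{\Gamma+T}(A_0)\to\mathcal O_\Gamma(A_0)\to0 .$$

Part (c) is Shokurov's saturation argument. By (a) we have $0<a\le1$. Put $x=d\operatorname{ord}_P(G|_T)$, and let $r$ be its denominator. Since $d\Psi_X$ is integral, $a\in\frac1{dr}\mathbb Z$.

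By (3) with $k=jd$, there is a section of $A_{jd}$ over an open subset of $X'$ that does not vanish along $P$. Regard it as a meromorphic section of $jd\,p^*D$. It is holomorphic on $O$, so a power of it extends to a section of a multiple of $D'$. Its divisor is therefore at least $jd\,G$. Restricting to $T$ gives $\lfloor jx+1-a\rfloor\ge jx$. If $r>1$, choose $j$ with $\{jx\}=1/r$. This gives $1/r\ge a$. ∎

The next proposition is the tower of [CWW], run over $X'$. Its untwisted local form goes back to Kawamata [Kaw].

**Proposition 3.** Let $X'$ be a model on which $S$ is not contracted, and let $S'$ be its transform. Every $x\in S'$ has a neighbourhood $U\subset X'$ such that $\sigma|_{S\cap O\cap U}$ extends to a section $\tilde\sigma$ of $m(K_X+S)+\sum L_j$ on $O\cap U$.

*Proof.* We work with germs along $q^{-1}(x)$, and write $S$ also for its strict transform in $Y$. Since $q$ is bimeromorphic, the adjoint ideal sequence and relative Nadel vanishing give the following (cf. [Laz, 9.5.1]).

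> **(E)** Let $H$ be a line bundle with $H\sim_{\mathbb Q}\Gamma\ge0$ and $S\not\subset\operatorname{Supp}\Gamma$. Then every section of $(K_S+H)\otimes\mathcal J(\Gamma|_S)$ extends to a section of $K_Y+S+H$.

Write $K_Y+S+C_j=p^*(K_X+S+B_j)$. The coefficients of $C_j$ are $<1$, and $-\lfloor C_j\rfloor$ is effective and supported in $G$. Put
$$P_j=p^*(K_X+S+L_j)-\lfloor C_j\rfloor=K_Y+S+\{C_j\}+p^*M_j,\qquad P=\sum P_j .$$
Then $\sigma$ defines a section of $P|_S$, and it suffices to extend this section to $P$.

The bundle $p^*M_j-\eta F_q$ is $q$-ample for $\eta>0$. Taking $\eta$ small, Bertini's theorem gives $P_j-K_Y-S\sim_{\mathbb Q}\Delta_j\ge0$, with $S\not\subset\operatorname{Supp}\Delta_j$ and $(S,\Delta_j|_S)$ klt.

Let $A=-cF_q$ and $Q_r=A+P_1+\dots+P_r$. Choose $c$ so large that $Q_0,\dots,Q_{m-1}$ are globally generated and all sections of $A|_S$ extend. For $k\ge0$ and $0\le r\le m$, consider the statement

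> $(T_{k,r})$: for every section $f$ of $Q_r|_S$, the section $\sigma^kf$ extends to $kP+Q_r$.

The statement $(T_{0,0})$ holds by the choice of $A$. Assume $(T_{k,r})$ with $r<m$. Extend $\sigma^kf_1$ and $\sigma^kf_2$ for two general sections $f_1,f_2$, and let $\Gamma_1,\Gamma_2$ be the divisors of the extensions. The restriction of $\frac12(\Gamma_1+\Gamma_2)+\Delta_{r+1}$ to $S$ is $k\operatorname{div}\sigma$ plus a klt boundary. Its multiplier ideal is therefore $\mathcal O_S(-k\operatorname{div}\sigma)$, and (E) gives $(T_{k,r+1})$.

Since $Q_m=A+P$, the statement $(T_{k,m})$ implies $(T_{k+1,0})$. So all the statements hold.

Fix a general section $f$ of $A|_S$, and let $\Gamma^{(k)}$ be the divisor of an extension of $\sigma^kf$. Then
$$P-K_Y-S\sim_{\mathbb Q}\frac{m-1}{mk}\big(\Gamma^{(k)}+cF_q\big)+\frac1m\sum\Delta_j .$$
For large $k$, the right side restricts on $S$ to $\frac{m-1}m\operatorname{div}\sigma$ plus a klt boundary. Its multiplier ideal contains $\sigma$, so (E) extends $\sigma$. ∎

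By normality, for sufficiently divisible $k$,
$$\tilde\sigma^{k/m}s_{kR}\ \text{ extends to a holomorphic section of }kD'\text{ on }U.\tag{4}$$
The restrictions of these sections to $S'$ glue to a nonzero section of $kD'|_{S'}$.

## 4. A minimal model program near a reducible fibre

**Proposition 4.** There are numbers $0=s_0<s_1<\cdots$, either ending with $\infty$ or tending to $\infty$, and models $(X^i,D^i)$ with $X^0=X$, such that the following hold.

- $S$ is not contracted on $X^i$.
- The divisor in (M1) is a sum $G=G_1+\dots+G_i$ of effective $\mathbb Q$-divisors.
- There are classes $\gamma_s^i=\gamma_0^i+sD^i$ on $X^i$, Kähler for $s_i<s<s_{i+1}$, with
$$p^*(\omega+sD)=q^*\gamma^i_s+\sum_{l\le i}(s-s_l)G_l.\tag{5}$$

Running the program on the central fibre follows Kollár [Kol]. The gluing of contractions follows ideas in [HX], and Step 6 adapts Shokurov's special termination.

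*Proof.* Suppose $X'=X^i$ has been constructed, with $\gamma_s=\gamma^i_s$ Kähler for $s$ slightly larger than $s_i$. Let $s_{i+1}$ be the supremum of the $s$ for which $\gamma_s$ is Kähler. If $s_{i+1}=\infty$, we stop. Otherwise put $\gamma=\gamma_{s_{i+1}}$.

**Step 1: adjunction to strata.** For $s>s_i$, (5) gives
$$q^*\gamma_s/s=K_Y+\Big(\Psi_X-\sum_l(1-s_l/s)G_l\Big)+p^*M+p^*\omega/s .$$
The divisor in parentheses is at least $\Lambda+\Psi$, and its coefficients outside $\Lambda$ are $<1$. Restrict to a stratum $T$. Add $\eta F_p-\eta'\Lambda_T$ to the divisor and subtract it from $p^*M+p^*\omega/s$, with $0<\eta'\ll\eta\ll1$. We obtain
$$(q^*\gamma_s/s)|_T=K_T+\Xi+\beta,\tag{6}$$
where $\beta$ is Kähler and $\Xi$ is snc with coefficients $<1$. By Lemma 2(a), the pushforward of $\Xi$ to $T'$ is effective.

**Step 2: contracting the central fibre.** Let $E_1,E_2,\dots$ be the components of $X_0'$. By (6) and (Q1), $\gamma|_{E_j}$ is the pullback of a Kähler class under a contraction $e_j:E_j\to Z_j$. Since $\gamma-\eta D'$ is Kähler for small $\eta>0$, the bundle $-D'$ is $e_j$-ample.

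Put $W_j=E_1\cup\dots\cup E_j$. We construct by induction $f_j:W_j\to\bar W_j$ with $f_{j*}\mathcal O=\mathcal O$ and $R^1f_{j*}\mathcal O=0$, whose restriction to each $E_l$ is $e_l$ followed by a finite map. Such a map has projective fibres and contracts exactly the $\gamma$-trivial curves. We start with $W_0=\emptyset$.

Let $\mathcal I$ be the ideal of $W_{j-1}$ in $W_j$. It is also the ideal in $E_j$ of the scheme-theoretic intersection $C=E_j\cap W_{j-1}$. Lemmas 1 and 2(b) give $R^1e_{j*}\mathcal I=0$. Hence $e_{j*}\mathcal O_C=\mathcal O_{\bar C}$ for a closed subspace $\bar C\subset Z_j$.

The fibres of $C\to\bar C$ are connected, projective and $\gamma$-trivial. So $f_{j-1}|_C$ factors through a map $\bar C\to\bar W_{j-1}$. This map is finite, because $e_j$ and $f_{j-1}$ contract the same curves in $C$.

Let $\bar W_j$ be the pushout of $Z_j$ and $\bar W_{j-1}$ along $\bar C$. It is a complex space by [Kau]. Since $W_j$ is the pushout of $E_j$ and $W_{j-1}$ along $C$, we obtain $f_j$. Its two cohomological properties follow by pushing forward
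$$0\to\mathcal I\to\mathcal O_{W_j}\to\mathcal O_{W_{j-1}}\to0 .$$

**Step 3: contracting the total space.** By (Q5), the last $f_j$ extends to a map $g:X'\to Z$, with $Z$ flat over $\Delta$. Nakayama's lemma gives $R^1g_*\mathcal O=0$ and $g_*\mathcal O=\mathcal O_Z$. By openness of ampleness, $-D'$ is $g$-ample.

By (4), every curve in $X'_0$ through a general point of $S'$ has nonnegative $D'$-degree. So the fibre of $g$ through such a point is a single point. Thus $g$ is bimeromorphic and does not contract $S'$.

Locally over $Z$, choose a general effective $H\sim_{\mathbb Q}p^*M-\frac12q^*D'-\eta F_q$. This is possible because the class is relatively ample for small $\eta>0$. For small $\eta'>0$, the divisor
$$\Delta'=q_*\big(\Lambda+\Psi+\eta F_q+H-\eta'\operatorname{div}t\big)$$
satisfies
$$(X',\Delta')\text{ is klt},\qquad K_{X'}+\Delta'\sim_{\mathbb Q}\tfrac12D'.\tag{7}$$

**Step 4: $\gamma$ descends to a Kähler class.** By (7), $R^kg_*\mathcal O=0$ for all $k>0$. So for a fibre $F$ of $g$, the group $H^2(F,\mathbb Z)$ is the Picard group of the germ of $X'$ along $F$. By the basepoint-free theorem, its numerically trivial elements are torsion. Hence $\gamma$ vanishes in $H^2(F,\mathbb R)$.

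The exponential sequence gives $R^1g_*\mathbb R=0$. The sequence $0\to\mathbb R\to\mathcal O\to\mathcal H\to0$ then gives $g_*\mathcal H=\mathcal H$ and $R^1g_*\mathcal H\subset R^2g_*\mathbb R$. By Leray, $\gamma=g^*\zeta$ for a class $\zeta$ on $Z$.

Let $\nu:\coprod Z_j\to Z_0$ be the finite surjection from Step 2. The same Leray argument shows that $e_j^*$ is injective on classes, so $\nu^*\zeta$ is Kähler. Fix a smooth representative $\zeta$ and a smooth $f$ with $\nu^*\zeta+dd^cf>0$.

We show that $\zeta$ is Kähler near every compact analytic $W\subset Z_0$, by induction on $\dim W$, as in [DP, Proposition 3.3]. Choose a nowhere dense analytic $W^\flat\subset W$ outside which $W$ is smooth and $\nu$ is a covering. The fibrewise average $\bar f$ of $f$ is bounded, smooth and uniformly strictly $\zeta$-psh on $W\setminus W^\flat$. By induction there is a smooth strictly $\zeta$-psh function $f^\flat$ near $W^\flat$.

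Let $\rho$ be quasi-psh, with logarithmic poles along $W^\flat$ and smooth elsewhere. For small $\eta$ and large $C$, the regularized maximum of $\bar f+\eta\rho$ and $f^\flat-C$ is strictly $\zeta$-psh on $W$ and equals $f^\flat-C$ near $W^\flat$. Extend it smoothly, keeping this equality. Then add a large multiple of a patched sum of squares of local equations of $W$. The result is strictly $\zeta$-psh near $W$.

So $\zeta$ is Kähler near $Z_0$. Since $\gamma$ is not Kähler, $g$ is not an isomorphism.

**Step 5: the next model.** By (7) and finite generation, the space
$$X^{i+1}=\operatorname{Proj}_Z\bigoplus_k g_*\mathcal O(kD')\qquad(k\text{ sufficiently divisible})$$
exists. The map $g^+:X^{i+1}\to Z$ is small, and the transform $D^{i+1}$ of $D'$ is $g^+$-ample.

On the normalized graph, let $G_{i+1}$ be the pullback of $D'$ minus the pullback of $D^{i+1}$. It is exceptional over $Z$, and $-G_{i+1}$ is ample over $Z$. By the negativity lemma it is effective. Its support is the full preimage of the locus in $Z$ over which $g$ or $g^+$ is not an isomorphism.

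Take the normalized graph of the whole chain $X^0\dashrightarrow\dots\dashrightarrow X^{i+1}$. Resolve it by blowing up centres over $\operatorname{Supp}\sum G_l$. This gives (M1)–(M3). The divisors $F_p$ and $F_q$ are positive combinations of the $G_l$ and the new exceptional divisors.

Finally put $\gamma_s^{i+1}=(g^+)^*\zeta+(s-s_{i+1})D^{i+1}$. This class satisfies (5) and is Kähler for $s$ slightly larger than $s_{i+1}$.

**Step 6: the $s_i$ do not accumulate.** Suppose $s_i\to s_*<\infty$. The strata of the $i$-th model correspond to the strata of $X_0$ that meet its open set $O$. These open sets decrease, so the set of strata is eventually constant.

Fix a surviving stratum $T$, and write $T^i$ for its image in $X^i$. We regard $G_i|_T$ as an effective divisor on a sufficiently high modification of $T$. We prove by induction on $\dim T$ that
$$G_i|_T=0\quad\text{for all large }i.\tag{8}$$
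By Step 5, (8) says that the $i$-th step is an isomorphism near $T^{i-1}$. Applied to all components of the central fibre, this contradicts the last sentence of Step 4.

For points, (8) holds because strata meet $O$. Assume now that all steps after the $i_1$-th are isomorphisms near the proper substrata of $T$.

For a prime divisor $P$ over $T$, let $a_i(P)$ be its log discrepancy with respect to $\Lambda_T+\Psi|_T$ on the $i$-th model. Then
$$a_i(P)=a_{i-1}(P)+\operatorname{ord}_P(G_i|_T).$$
Suppose $P$ is a divisor on some $T^l$ and $a_l(P)>a_{i_1}(P)$. By Lemma 2(a), $a_{i_1}(P)<a_l(P)\le1$. Also the centre of $P$ on $T^{i_1}$ avoids the proper substrata. Only finitely many $P$ have these two properties, because $\Psi|_T$ is snc with coefficients $<1$. Each of them has $a_{i_1}(P)>0$.

For such a $P$, Lemma 2(c) confines $a_l(P)$ to a fixed finite set whenever $P$ is a divisor on $T^l$. So either $P$ is a divisor on only finitely many $T^l$, or $a_l(P)$ is eventually constant. Hence there is $i_0$ such that
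$$G_i|_T\text{ is exceptional over }T^l\quad\text{whenever }i_0<i\le l.\tag{9}$$

Now work on the $i_0$-th model. Choose a log resolution $r:W\to T^{i_0}$ that dominates $T$ and has an effective exceptional anti-ample divisor. By (6), there is an effective divisor $H$, whose support is the whole exceptional divisor, such that $\xi=r^*\gamma_{s_*}/s_*+H$ has the form $K_W+\Xi+\beta$ required in (Q2).

Fix $s'\in(s_{i_0},s_{i_0+1})$ and a Kähler class $\kappa=r^*\gamma_{s'}-F$, with $F\ge0$ exceptional. For small $\tau>0$ we have $H-\tau F\ge0$ and
$$\xi+\tau\kappa=c\,r^*\gamma_s+H-\tau F,\qquad c=\frac1{s_*}+\tau,\quad s=\frac{1+\tau s'}{c}<s_* .$$

Adding an effective exceptional divisor to a pulled-back class adds its orders to the minimal multiplicities. By (5) and (9), the pullback of $\gamma_s$ is the pullback of a nef class on some $T^l$, plus the exceptional divisor $\sum_{i>i_0}(s-s_i)_+G_i|_T$. It follows that $\xi$ is pseudoeffective, and that
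$$\nu_P(\xi+\tau\kappa)=\operatorname{ord}_P(H-\tau F)+\sum_{i>i_0}\Big(1-\frac{s_i}{s_*}-\tau(s_i-s')\Big)_+\operatorname{ord}_P(G_i|_T).$$

Each term is convex in $\tau$. If $\operatorname{ord}_P(G_i|_T)>0$, the $i$-th term has a corner at $\tau_i=(1-s_i/s_*)/(s_i-s')$. Since $\tau_i\to0$, (Q2) forces (8). ∎

In particular, for every $\varepsilon>0$ the class $D+\varepsilon\omega$ is big on $X_t$ for small $t\ne0$. By constancy of the volume in (Q3), it is big for every $t\in\Delta^*$. Thus $D$ is pseudoeffective on all these fibres, and the second part of (Q3) applies.

## 5. A uniform estimate on one component

We need two elementary lemmas. Write $\operatorname{MA}(b)$ for $(\theta+\varepsilon\omega+dd^cb)^n$ on a fibre.

**Lemma 5.** Let $X'$ be a model, and let $Z\subset X'$ be an analytic set containing no component of $X_0'$. Let $U$ be a neighbourhood of $x\in X_0'$. There are a neighbourhood $U'$ of $x$ and a compact set $Q\subset U\setminus Z$ such that
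$$\sup_{U'\cap X'_t}w\le\sup_{Q\cap X'_t}w$$
for every $t$ and every psh function $w$ on $U\cap X_t'$.

*Proof.* Since $\dim(Z\cap X_0')\le n-1$, we can choose $f=(f_1,\dots,f_{n-1})$ vanishing at $x$ such that $\{t=f=0\}$ meets $Z$ at most in $x$, within a small closed ball $\bar{\mathbb B}\subset U$ about $x$. Let $Q\subset U\setminus Z$ be a compact neighbourhood of $\{t=f=0\}\cap\partial\mathbb B$. For $y$ near $x$, the fibre of $(t,f)$ through $y$ has positive dimension at every point, and it meets $\partial\mathbb B$ inside $Q$. Apply the maximum principle on this fibre. ∎

For functions with a fixed lower bound on $dd^cw$, the lemma holds up to a fixed additive constant.

**Lemma 6.** Let $\Omega\subset X_t$ be an open set on which $\mu_t$ is smooth and the solution $u_t$ of (2) is locally bounded. Let $b$ be locally bounded and $(\theta+\varepsilon\omega)$-psh on $\Omega$. If $\operatorname{MA}(b)\ge ve^b\mu_t$ and $\{u_t<b\}\Subset\Omega$, then $b\le u_t$ on $\Omega$.

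*Proof.* The Bedford–Taylor comparison principle gives
$$\int_{\{u_t<b\}}e^b\mu_t\le\int_{\{u_t<b\}}e^{u_t}\mu_t .$$
So $b\le u_t$ almost everywhere, and hence everywhere. ∎

Let $S_0=S,S_1,S_2,\dots$ be the components of $X_0$. Choose $V=\sum_{j\ne0}a_jS_j\ge0$ such that
$$\int_{S_j}(\theta+\omega+\theta_V)\wedge\omega^{n-1}<0\qquad(j\ne0).\tag{10}$$
To see that this is possible, put $a_0=0$ and $c_{ij}=\int_{S_i\cap S_j}\omega^{n-1}$. Then
$$\int_{S_j}\theta_V\wedge\omega^{n-1}=\sum_{i\neq j}c_{ij}(a_i-a_j).$$
This is the Laplacian of a connected weighted graph. Solve the Dirichlet problem with a large negative right side. The solution is nonnegative by the minimum principle. Fix $\tau>0$ with $V\le\tau R$.

On $S$ define the $\theta$-psh function $\varphi=\frac1m\log|\sigma|^2+\lambda_R$, using the metric induced from $D$ and $R$. Scale $\sigma$ so that $\varphi\le0$. Let $dV_S$ be a smooth volume form on $S$. Since $dV_0$ is comparable to $e^{-\lambda_{\partial S}}dV_S$, we have
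$$e^{\varphi}\mu_0\le Ce^{-\lambda_B}dV_S.\tag{11}$$
The function $e^{-\lambda_B}$ lies in $L^p(S)$ for some $p>1$.

**Proposition 7.** For every sufficiently small $\delta>0$ there are a $\theta$-psh function $u$ near $X_0$ and a $(\theta+\omega+\theta_V)$-psh function $w\not\equiv-\infty$ on $S$ such that
$$u|_S\ge\varphi+\delta w-C .$$

*Proof.* Take $\delta\le\min(\frac12,\frac1{1+\tau})$ so small that
$$I=\int_Se^{(1-\delta)\varphi-\delta\lambda_V}\mu_0<\infty .$$
This is possible by (11) and Hölder's inequality.

Let $\varepsilon=1/s\le1$, with $s$ not one of the $s_i$. Let $X'$ be the corresponding model. Below, $C$ is independent of $\varepsilon$, while $C_\varepsilon$ may depend on it. Neither depends on $t$.

By (5), there are a Kähler form $\omega'$ on $X'$, a divisor $0\le N\le G$, and a function $\Theta=\lambda_N+\text{(smooth)}$ on $Y$ with
$$p^*(\theta+\varepsilon\omega)+dd^c\Theta=q^*\omega'+[N].$$

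**Step 1: an upper bound.** Let $u^\varepsilon=(u_t)$ be given by (2). Then $\int_{X_t}e^{u_t}\mu_t=1$. The mean value inequality bounds $u^\varepsilon$ above on compact subsets of $X\setminus\operatorname{Sing}X_0$, uniformly in $\varepsilon$. By Lemma 5, $u^\varepsilon\le C$ over a fixed smaller disc. So $u^\varepsilon$ extends across $X_0$ as a $(\theta+\varepsilon\omega)$-psh function.

**Step 2: a lower bound depending on $\varepsilon$.** Let $\Sigma$ be the reduced support of $G+p^*X_0+p^*B$, with the strict transform of $S$ removed. Perturbing a small multiple of $F_q$, choose $F\ge0$ with support $\Sigma$, and metrics, such that $q^*\omega'-\theta_F$ is Kähler. We claim that for $0<\eta<1$ and small $t\ne 0$,
$$u_t\ge\Theta+\eta\lambda_F-C_{\varepsilon,\eta}.\tag{12}$$

Choose $0<\kappa<1$ with $\kappa\Sigma\le\eta F$, and put
$$b=\Theta+\eta\lambda_F+\eta'\sum_{P\subset\Sigma}e^{\kappa\lambda_P}.$$
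For small $\eta'>0$, the form $p^*(\theta+\varepsilon\omega)+dd^cb$ dominates, outside $\Sigma$, a conic metric of angle $2\pi\kappa$ along $\Sigma$.

Take snc coordinates near a point of $Y_0$ in which $t$ is a monomial. Let $z_i$, $i\in J$, define $\Sigma+S$. Let $z_0$ be a coordinate dividing $t$, chosen to define $S$ if $S$ passes through the point. Then
$$\operatorname{MA}(b)\wedge\Big|\frac{dt}t\Big|^2\ge c\,|z_0|^{-2}\prod_{i\in J\setminus\{0\}}|z_i|^{2\kappa-2}\,dV_Y .$$
Since $(X,X_0+B^h)$ is log canonical and $\Theta$ is bounded above,
$$e^b\mu_t\wedge\Big|\frac{dt}t\Big|^2\le C_{\varepsilon,\eta}\,e^{\eta\lambda_F}\prod_{i\in J}|z_i|^{-2}\,dV_Y .$$
So $b$ minus a constant independent of $t$ is a subsolution of (2) on $Y_t\setminus\Sigma$. Because $u_t$ has minimal singularities, $u_t-\Theta$ is bounded below on each fibre. Hence $b-u_t\to-\infty$ along $\Sigma$, and Lemma 6 gives (12).

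**Step 3: normalized potentials.** Call a $(\theta+\varepsilon\omega)$-psh function $\chi_t$ on $X_t$ *normalized* if $\sup_{X_t}(\chi_t+\lambda_V)=0$. Such functions have two properties.

(i) *Along a subsequence of any sequence $t\to0$, the functions $\chi_t+\lambda_V$ converge on $S\setminus\partial S$, in $L^1_{\rm loc}$ in product charts, to a $(\theta+\omega+\theta_V)$-psh function $w$ on $S$ with $-C\le\sup w\le0$.*

Indeed, on each $S_j\setminus\operatorname{Sing}X_0$ a subsequence either converges in $L^1_{\rm loc}$ or tends locally uniformly to $-\infty$. A limit is nonpositive, so it extends to a $(\theta+\omega+\theta_V)$-psh function on $S_j$. By (10), this is impossible for $j\ne0$. By Lemma 5 on $X$, the supremum over a fixed compact subset of $X\setminus\operatorname{Sing}X_0$ is at least $-C$. Hartogs' lemma now gives (i).

For the second property, fix a smooth metric on $D'$. On each open set $U$ of Proposition 3, use (4) to define the quasi-psh function
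$$\ell=\tfrac1k\log|\tilde\sigma^{k/m}s_{kR}|^2 .$$
We use finitely many such sets, shrunk as needed, that cover $S'$.

(ii) *On these sets, $\chi_t-\Theta+\tau\ell\le C_\varepsilon$ for all small $t\neq 0$ and all normalized $\chi_t$.*

Indeed, $\chi_t-\Theta$ is $\omega'$-psh on $O\cap X_t'$. For small $t\ne0$ the fibre $X_t'$ is normal and $X'_t\setminus O$ has codimension at least two, so this function extends to $X_t'$. On compact subsets of $O\cap U$ we have
$$\chi_t-\Theta+\tau\ell\le-\lambda_V+\tau\lambda_R+C_\varepsilon\le C_\varepsilon .$$
Lemma 5 with $Z=X'\setminus O$ gives (ii). This is where we need the vanishing order supplied by the tower: $\tau$ is independent of the model.

Finally, (M1) and $N\le G$ give
$$\varphi\le\ell+\Theta+C_\varepsilon\quad\text{on }S\cap O.\tag{13}$$

**Step 4: comparison near $S$.** We compare $u_t$ with the solution of an auxiliary Monge–Ampère equation, in the spirit of [GPT].

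Let $Z\subsetneq S$ be a nonempty analytic set containing $\{\sigma=0\}$ and $S\cap p(\Sigma)$. Choose an $\omega$-psh function $\rho$ on $S$ with $\sup\rho=0$, smooth outside $Z$ and with logarithmic poles along $Z$. Then $\varphi_\varepsilon=\varphi+\frac\varepsilon2\rho$ is smooth and strictly $(\theta+\varepsilon\omega)$-psh on $S\setminus Z$. Fix $\eta$ in (12) so small that
$$\eta\lambda_F\ge\tfrac\varepsilon8\rho-C_\varepsilon\quad\text{on }S\setminus Z.\tag{14}$$

For large $a$, put $\Omega=\{\rho>-a\}\Subset S\setminus Z$. A smooth trivialization of $\pi$ near $\bar\Omega$ transports $\Omega$ to $\Omega_t\subset X_t$, together with the functions $\varphi_\varepsilon$ and $\rho$. For $t$ small, depending on $a$, the function $\varphi_\varepsilon$ is still $(\theta+\varepsilon\omega)$-psh on $\Omega_t$. Also the measure
$$\mu'_t=\mathbf 1_{\Omega_t}\,e^{(1-\delta)\varphi_\varepsilon-\delta\lambda_V}\mu_t$$
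has mass $I_t\le2I$. By [BEGZ, Theorems A and B], there is a normalized $\chi_t$ with minimal singularities such that $\operatorname{MA}(\chi_t)=v\mu_t'/I_t$. Both $\chi_t$ and $u_t$ are locally bounded on $O\cap X_t$.

On $\Omega_t$ put
$$b_t=(1-\delta)\varphi_\varepsilon+\delta\chi_t-\log(2I/\delta^n).$$
Since $\chi_t\le-\lambda_V$,
$$\operatorname{MA}(b_t)\ge\delta^n\operatorname{MA}(\chi_t)\ge v\,e^{b_t}\mu_t .$$

By continuity, (13) and (14) hold on $\bar\Omega_t$ for small $t$, after increasing $C_\varepsilon$ by $1$. The function $\ell$ is bounded above, and $1-\delta-\delta\tau\ge0$. So (ii) and (13) give
$$b_t\le\Theta+(1-\delta-\delta\tau)\ell+\tfrac\varepsilon4\rho+C_\varepsilon\le\Theta+\tfrac\varepsilon4\rho+C_\varepsilon .$$
With (12) and (14), this yields
$$b_t-u_t\le\tfrac\varepsilon8\rho+C_\varepsilon,$$
where $C_\varepsilon$ is independent of $a$. For large $a$, the right side is negative near $\partial\Omega_t$. Lemma 6 gives $u_t\ge b_t$ on $\Omega_t$.

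Let $t\to0$ along a subsequence for which the convergence in (i) holds almost everywhere. The function $u^\varepsilon$ is upper semicontinuous, and $\varphi,\rho,\lambda_V\le0$. We obtain
$$u^\varepsilon|_S\ge\varphi+\tfrac\varepsilon2\rho+\delta w-\log(2I/\delta^n)\quad\text{a.e. on }\Omega.\tag{15}$$
No constant depending on $\varepsilon$ remains.

**Step 5: the limit.** Take $\varepsilon_k\downarrow0$, and choose the sets $\Omega_k$ so that $S\setminus\Omega_k$ has measure less than $2^{-k}$. The functions $\rho_k$ and $w_k$ in (15) lie in fixed compact families of quasi-psh functions. After passing to a subsequence, $\varepsilon_k\rho_k\to0$ and $w_k\to w\not\equiv-\infty$ almost everywhere. Put
$$u=\lim_{l\to\infty}\Big(\sup_{k\ge l}u^{\varepsilon_k}\Big)^* .$$
By Step 1 and (15), $u$ is $\theta$-psh and satisfies the required inequality almost everywhere on $S$. Both sides are quasi-psh, so the inequality holds everywhere. ∎

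## 6. Proofs of the main results

*Proof of Theorem C.* The line bundle
$$\mathcal L=(m-1)K+\sum L_j=(m-1)D+B^h+M+mB^v$$
has a semipositively curved metric $h$ with weight
$$\Phi=(m-1)u+\lambda_{B^h}+m\lambda_{B^v}$$
relative to the chosen smooth metrics. This is the analogue of the metric $h_\infty^{(m-1)/m}(h_1\cdots h_m)^{1/m}$ of [CWW].

Regard $\sigma$ as a section $\sigma'$ of $(K+\mathcal L)|_S$. Then $\log|\sigma'|^2=m\varphi+m\lambda_{B^v}+O(1)$. Proposition 7 and (11) give
$$|\sigma'|^2e^{-\Phi-\lambda_{\partial S}}\le C\,e^{-\lambda_B-(m-1)\delta w}.$$
Skoda's integrability exponent is uniform over all $(\theta+\omega+\theta_V)$-psh functions on $S$. So for small $\delta$ the right side lies in $L^p(S)$ for some $p>1$. By Hölder's inequality, there is $\eta>0$ with
$$\int_S|\sigma'|^2e^{-(1+\eta)\Phi-\lambda_{\partial S}}\,dV_S<\infty .$$

We finish with a Hölder argument as in [ZZ]. In a coordinate ball meeting $S$, write $S=\{z=0\}$ and $t=zg$. Fix $0<a<\eta$. The Ohsawa–Takegoshi theorem gives a local extension $f$ of $\sigma'$ with
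$$\int|f|^2e^{-(1+\eta)\Phi}|g|^{-2}|z|^{-2+2a}<\infty .$$
So $f$ is divisible by $g$ and lies in $\mathcal I(h)$. Away from $S$, take $f=0$.

The difference $f'$ of two such local extensions is divisible by $t$. Hence both
$$|f'|^2e^{-(1+\eta)\Phi}|t|^{-2+2a}\qquad\text{and}\qquad|f'|^2|t|^{-2-2a/\eta}$$
are locally integrable. Hölder's inequality, with exponents $1+\eta$ and $(1+\eta)/\eta$, shows that $|f'|^2e^{-\Phi}|t|^{-2}$ is locally integrable.

The local extensions therefore define a section of $(K+\mathcal L)\otimes\mathcal I(h)/\mathcal I(h|t|^{-2})$. By (Q4) it lifts to a section near $X_0$. The lift agrees with each $f$ modulo $t$, so it has the required restrictions. ∎

*Proof of Theorem A.* By Hironaka's theorems, some modification of $X$ is a Kähler manifold near its central fibre. Apply semistable reduction [KKMS]. It consists of a finite base change, normalization and projective modifications, so the total space remains Kähler near the central fibre.

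The nearby fibres change only bimeromorphically. Distinct components of the old central fibre are dominated, generically finitely, by distinct components of the new one. Plurigenera do not decrease under generically finite covers. So we may assume that $X$ is a Kähler manifold and $X_0$ is reduced and snc.

Apply Theorem C with $L_j=B_j=0$ to every component. It shows that the restrictions to $X_0$ of sections of $mK$ span a space of dimension at least $\sum P_m(S_i)$. This dimension is the rank of the locally free sheaf $\pi_*\mathcal O(mK)$, which equals $P_m(X_t)$ for small $t\ne0$. ∎

*Proof of Corollary B.* Since $X_0$ is normal and connected, $X$ is normal near $X_0$, and the nearby fibres are normal and irreducible. Theorem A gives $P_m(X_0)\le P_m(X_t)$.

Conversely, pluricanonical forms on a resolution of $X$ give sections of the reflexive sheaf $\omega_X^{[m]}$. A section of this sheaf that vanishes on $X_0^{\rm reg}$ is divisible by $t$. So for small $t\ne0$,
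$$P_m(X_t)\le\operatorname{rank}\pi_*\omega_X^{[m]}\le h^0(X_0^{\rm reg},mK_{X_0})=P_m(X_0).$$
The last equality holds because $X_0$ has canonical singularities. ∎

*Proof of Corollary D.* We may make a cyclic base change, since averaging an extension undoes it. By semistable reduction with boundary (cf. [KM98, 7.17]), we may then choose a projective modification $\mu:X'\to X$ such that $X'$ is smooth, $X_0'$ is reduced, and $X_0'+\sum\mu^*B_j+\operatorname{Exc}(\mu)$ has snc support. Let $S$ be the strict transform of $X_0$, and put
$$L_j'=\mu^*L_j-\lfloor\mu^*B_j\rfloor,\qquad B_j'=\{\mu^*B_j\}.$$

By the definition of multiplier ideals, local sections of $(K_{X_0}+L_j)\otimes\mathcal J(B_j|_{X_0})$ pull back to sections of $K_S+L_j'$. So the given section pulls back to a section of $mK_S+\sum L_j'$. Extend it by Theorem C and push the extension forward to $X$. ∎

## References

[BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).

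[CDM] J. Cao, J.-P. Demailly, S. Matsumura, *A general extension theorem for cohomology classes on non reduced analytic subspaces*, Sci. China Math. 60 (2017).

[CRW] J. Chen, S. Rao, K. Wang, *Matsumura's extension problem for pluricanonical forms in Kähler families I*, arXiv:2609.40040.

[CWW] C.-Y. Chi, C.-L. Wang, S.-S. Wang, *Extensions of multiply twisted pluri-canonical forms*, Pure Appl. Math. Q. 7 (2011).

[DHP] O. Das, C. Hacon, M. Păun, *On the 4-dimensional minimal model program for Kähler varieties*, Adv. Math. 443 (2024).

[DNWZ] Deng, Ning, Wang, Zhou, *Invariance of plurigenera for Kähler families with nef canonical bundles*, arXiv:2609.37804.

[DP] J.-P. Demailly, M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. 159 (2004).

[Fuj] O. Fujino, *Minimal model program for projective morphisms between complex analytic spaces*, arXiv:2201.11315.

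[GPT] B. Guo, D. H. Phong, F. Tong, *On $L^\infty$ estimates for complex Monge–Ampère equations*, Ann. of Math. 198 (2023).

[HL] Z. Hu, K. Liu, *Invariance of log plurigenera in families of compact Kähler manifolds*, arXiv:2611.34933.

[HX] C. Hacon, L. Xie, *On the Kähler MMP and the transcendental base-point-free theorem*, arXiv:2607.24986.

[Kau] B. Kaup, *Über Kokerne und Pushouts in der Kategorie der komplex-analytischen Räume*, Math. Ann. 189 (1970).

[Kaw] Y. Kawamata, *Deformations of canonical singularities*, J. Amer. Math. Soc. 12 (1999).

[KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339, 1973.

[KM92] J. Kollár, S. Mori, *Classification of three-dimensional flips*, J. Amer. Math. Soc. 5 (1992).

[KM98] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.

[Kol] J. Kollár, *Deformations of varieties of general type*, Milan J. Math. 89 (2021).

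[Laz] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.

[LPWZ] Li, Păun, Wang, Zhou, *Psh variation of singular Kähler–Einstein metrics and invariance of plurigenera for smooth Kähler families*, arXiv:2610.07826.

[LW] K. Liu, X. Wan, *Invariance of logarithmic plurigenera and adjoint volumes in Kähler families*, arXiv:2610.26519.

[Nak] N. Nakayama, *The lower semi-continuity of the plurigenera of complex varieties*, Adv. Stud. Pure Math. 10 (1987).

[Pău] M. Păun, *Siu's invariance of plurigenera: a one-tower proof*, J. Differential Geom. 76 (2007).

[Siu] Y.-T. Siu, *Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type*, in Complex Geometry (Göttingen, 2000), Springer, 2002.

[Tak] S. Takayama, *On the invariance and the lower semi-continuity of plurigenera of algebraic varieties*, J. Algebraic Geom. 16 (2007).

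[ZZ] X. Zhou, L. Zhu, *Optimal $L^2$ extension of sections from subvarieties in weakly pseudoconvex manifolds*, Pacific J. Math. 309 (2020).
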